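\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\usepackage[title]{appendix}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\di}{div}
\def\pf{\noindent{\bf Proof.\quad}}
\def\epf{\hfill$\Box$\medskip}

\begin{document}

\title{Implosion with bounded temperature for the Euler--Fourier system of heat-conducting gas flows in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that smooth flows of an inviscid, heat-conducting ideal gas in dimension three can implode in finite time, for any positive temperature-dependent specific heat and conductivity. The density blows up at one point, while the velocity stays bounded and the temperature stays H\"older continuous and almost constant. The singularity is described by a smooth self-similar solution of the isothermal Euler equations.
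\end{abstract}

\section{Introduction}

A wave converging to a point can compress a gas very strongly. In hot gases and plasmas, electrons or radiation carry heat much more efficiently than momentum, and it is customary to keep heat conduction and neglect viscosity \cite{ZR}. For an ideal gas with density $\rho$, velocity $u$, temperature $\theta$ and pressure $\rho\theta$, this gives the Euler--Fourier system
\begin{equation}\label{EF}
\begin{cases}
\rho_t+\di(\rho u)=0,\\
\rho(u_t+u\cdot\nabla u)+\nabla(\rho\theta)=0,\\
c_v(\theta)\rho(\theta_t+u\cdot\nabla\theta)+\rho\theta\di u=\di(\kappa(\theta)\nabla\theta),
\end{cases}
\qquad x\in\R^3.
\end{equation}
Our only assumption on the specific heat and the conductivity is
\begin{equation}\label{coef}
c_v,\ \kappa\in C^\infty(0,\infty),\qquad c_v>0,\quad \kappa>0.
\end{equation}
It covers polytropic gases with any adiabatic exponent $\gamma=1+1/c_v>1$, constant conductivity, Spitzer's law $\kappa=\theta^{5/2}$, and every other power law.

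Smooth solutions of \eqref{EF} exist locally in time \cite{VH,Kaw}. Conduction does not prevent the steepening of waves, as Dafermos and Hsiao \cite{DH} showed in one dimensional thermoelasticity. We refer to \cite{CFK,Serre} for weak solutions. A different question is whether the solution itself, and not just its gradient, can become unbounded. Whether dissipation limits this kind of cumulation is an old problem in gas dynamics \cite{Zab}. A formal analysis of converging shocks by Zababakhin and Simonenko \cite{ZS} predicts that conduction keeps the temperature finite at the focus, but not the density.

Without conduction, much is known. After Guderley's converging shock \cite{Gud}, implosions from smooth data were found by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} for the isentropic Euler and Navier--Stokes equations. Buckmaster, Cao-Labora and G\'omez-Serrano \cite{BCG} obtained smooth profiles for all $\gamma>1$. See \cite{SWWZ,CGSS,CCSV} for monatomic and nonradial flows, \cite{CSV} for a non-isentropic family, and \cite{CRS} for instability. For the isothermal Euler equations, Jenssen and Tsikkou \cite{JT} constructed self-similar weak solutions with unbounded density and bounded velocity. They did not seek $C^\infty$ regularity across the sonic cone.

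Two recent papers are closest to our problem. Li and Zhai \cite{LZ} prove implosion with bounded entropy when $\kappa=0$, and leave the case $\kappa>0$ open \cite[Section 1.5]{LZ}. Gu and Huang \cite{GH} prove implosion for a viscous gas with constant viscosity and conductivity, for a set of exponents $\gamma<1+2/\sqrt3$. In both papers the flow is asymptotically isentropic and the temperature blows up.

Conduction can be treated as a perturbation of such a flow only if the P\'eclet number of the imploding core is large. For blowup at time $T$, this number has size
\begin{equation}\label{Pe}
(T-t)\,\rho\theta/\kappa(\theta).
\end{equation}
For an isentropic monatomic gas with Spitzer's law, for example, it has size $T-t$, so conduction is the dominant effect. We show that \eqref{EF} always has implosions in this opposite regime.

\begin{theorem}\label{main}
There is a constant $a\in(0.47,\frac23)$ with the following property. For any $c_v,\kappa$ satisfying \eqref{coef} and any $\varepsilon>0$, there exist $T>0$ and a smooth radial solution of \eqref{EF} on $[0,T)\times\R^3$, initially equal to a constant state $(1,0,\theta_\infty)$ for $|x|\geq2$, such that
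\begin{equation}\label{rhob}
C^{-1}\leq\frac{\rho(t,x)}{1+(T-t+|x|)^{-a}}\leq C,\qquad |u(t,x)|\leq C,
\end{equation}
and $|\theta(t,x)-1|\leq\varepsilon$. The temperature extends to a H\"older continuous function on $[0,T]\times\R^3$.
\end{theorem}

\begin{remark}
Theorem \ref{detail} describes the initial data and the asymptotic profile, and shows that the implosion survives radial perturbations after finitely many parameters are adjusted. A change of units only changes $c_v$ and $\kappa$, so the reference density, the reference temperature and the radius $2$ are arbitrary.
\end{remark}

To our knowledge, this is the first blowup of the amplitude from smooth data for \eqref{EF}. It realizes, without shocks, the behavior predicted in \cite{ZS}. Such behavior is impossible for these data when $\kappa=0$, since the entropy is then transported and a large density forces a large temperature.

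The proof has two main parts. First, we need a smooth self-similar isothermal flow with $\rho\sim(T-t)^{-a}$ and $a<1$, so that \eqref{Pe} tends to zero. We find it by shooting between two consecutive resonances at the sonic point. This strategy is due to \cite{MRRS,BCG}, and the pair of resonances is the one used in \cite{BCG} for $\gamma>1$. In our variables all the required inequalities can be checked by hand.

Second, we must show that the flow really becomes isothermal. Here the difficulty is that the compression work $\rho\theta\di u$ heats the core at the non-integrable rate $(T-t)^{-1}$. We differentiate the heat equation in time and use the Euler equations to replace the time derivatives in its source by space derivatives. An $L^2$ version of this step appears in Chen, Huang and Xu \cite{CHX} for a coupled heat and wave system; see also \cite{CHL}. We combine it with a superharmonic barrier to get the integrable bound $|\theta_t|\leq C(T-t)^{-1+1/40}$. The remaining scheme, with high order energy estimates and a topological choice of finitely many unstable modes, is that of \cite{MRRS,BCG}.

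Section 2 states the properties of the profile and gives the linear estimates. Section 3 contains the similarity variables, the initial data and the precise theorem. Sections 4 and 5 prove the pointwise and the energy estimates by a bootstrapping argument. In Section 6 we select the parameters and obtain the blowup. The profile is constructed in Appendix A.

\section{Isothermal profile and linear estimates}

We write $\jy=(1+|y|^2)^{1/2}$. A vector field is called radial if it has the form $g(|y|)y/|y|$. The symbol $\nabla^j$ denotes the full tensor of derivatives of order $j$, with its Euclidean norm.

\begin{proposition}\label{profile}
There exist $a\in(0.47,\frac23)$, $c_0\in(0,1)$ and a smooth radial pair $\bar Z=(\bar Q,\bar U)$ on $\R^3$ with $\bar Q(0)=0$, such that $w:=y+\bar U=W(|y|)y/|y|$ satisfies
\begin{equation}\label{prof}
w\cdot\nabla\bar Q+\di\bar U+a=0,\qquad w\cdot\nabla\bar U+\nabla\bar Q=0.
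\end{equation}
The symmetric matrix $\nabla w$ satisfies $\nabla w\geq c_0I$, and
\begin{equation}\label{tail}
|\bar U|+|\bar Q+a\log\jy|\leq C,\qquad |\nabla^j\bar Z|\leq C_j\jy^{-j}\quad(j\geq1).
\end{equation}
\end{proposition}

The proof is in Appendix A. We now fix
\begin{equation}\label{mk}
\Lambda=1+\|\nabla\bar Z\|_{L^\infty},\qquad\text{an integer }m\geq20\Lambda/c_0,\qquad k=m+2,\qquad\sigma=\tfrac1{40}.
\end{equation}
The linearization of the isothermal equations at $\bar Z$ acts on $f=(\varphi,v)$ by
\[
Lf=-\big(w\cdot\nabla\varphi+\di v+v\cdot\nabla\bar Q,\ \ w\cdot\nabla v+\nabla\varphi+v\cdot\nabla\bar U\big).
\]
Let $R$ be a radius with $W(R)>1$, and let $X$ be the space of radial pairs in $H^m(B_R)$.

\begin{lemma}\label{linear}
The equation $f_s=Lf$, with no boundary condition, defines a strongly continuous semigroup $e^{sL}$ on $X$. Smooth solutions of $f_s=Lf+\mathcal N$ on $\overline{B_R}$ obey Duhamel's formula. There are $\delta_1\in(0,\sigma)$, $\eta_1>0$ and a finite rank projection $\Pi$ commuting with $e^{sL}$, such that for $s\geq0$
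\begin{equation}\label{dich}
\|e^{sL}(I-\Pi)\|_{X\to X}\leq Ce^{-(\delta_1+\eta_1)s},\qquad
\|e^{-sL}\Pi\|_{X\to X}\leq Ce^{(\delta_1-\eta_1)s}.
\end{equation}
\end{lemma}

\pf The system is symmetric hyperbolic. The boundary term in its $L^2(B_R)$ energy identity is
\[
-\frac12\int_{\partial B_R}\Big(W(R)|f|^2+2\varphi\,v\cdot\frac yR\Big)\leq0.
\]
Hence $\|f(s)\|_{L^2(B_R)}\leq e^{Cs}\|f(0)\|_{L^2(B_R)}$, and solutions in $B_R$ are unique. To construct them, extend the data to $H^m(\R^3)$, cut off $w$ outside $B_{2R}$, solve on $\R^3$ and restrict. Uniqueness gives the semigroup property, the preservation of symmetry, and Duhamel's formula.

Now apply $\nabla^m$ to the equation. The boundary term keeps its sign. Since $\nabla w\geq c_0I$, the $m$ terms with exactly one derivative on $w$ give a damping of at least $mc_0$. With all norms taken on $B_R$,
\[
\frac12\frac d{ds}\|\nabla^mf\|_{L^2}^2\leq\Big(\frac32+2\Lambda-mc_0\Big)\|\nabla^mf\|_{L^2}^2+C\|f\|_{H^{m-1}}\|\nabla^mf\|_{L^2}
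\leq-\|\nabla^mf\|_{L^2}^2+C\|f\|_{L^2}^2.
\]
Therefore, for every positive integer $n$,
\[
\|e^{nL}f\|_X\leq Ce^{-n}\|f\|_X+C_n\|f\|_{L^2(B_R)}.
\]
We use Hennion's theorem \cite{Hen}: if a bounded operator $\mathcal T$ satisfies $\|\mathcal T^nf\|\leq r_n\|f\|+C_n|f|$, and the unit ball is precompact for the norm $|\cdot|$, then its essential spectral radius is at most $\liminf r_n^{1/n}$. Thus the spectrum of $e^L$ in $\{|z|>e^{-1}\}$ consists of isolated eigenvalues of finite algebraic multiplicity.

Choose $\delta_1\in(0,\sigma)$ so that the circle $|z|=e^{-\delta_1}$ misses the spectrum, and let $\Pi$ be the Riesz projection for the exterior of this circle. It is real, has finite rank, and commutes with the semigroup. On its range the semigroup extends to a group. The spectral radius formula gives \eqref{dich}.
\epf

By density, we can fix radial $f_1,\dots,f_N\in C_c^\infty(B_{2R})$ such that $\Pi f_1,\dots,\Pi f_N$ is a basis of the range of $\Pi$. We also set $\delta=\frac34\delta_1$.

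\section{Basic setup and main results}

Let
\[
q=\log\rho,\qquad\Theta=\mathcal K(\theta):=\int_1^\theta\kappa(z)\,dz,\qquad V=(q,u,\Theta).
\]
We regard $\theta$, $\kappa$, $B=\kappa/c_v$ and $A=\theta B$ as functions of $\Theta$. With $D_t=\partial_t+u\cdot\nabla_x$, the system \eqref{EF} reads
\begin{equation}\label{phys}
D_tq+\di u=0,\qquad D_tu+\theta\nabla q+\kappa^{-1}\nabla\Theta=0,\qquad D_t\Theta+A\di u=B\rho^{-1}\Delta\Theta.
\end{equation}

We use the standard local theory of symmetric hyperbolic-parabolic systems \cite{VH,Kaw}. Suppose that $V(0)$ differs from a constant state $V_\infty$ by an element of $H^\infty=\bigcap_jH^j(\R^3)$, and that $\theta(0)$ takes values in a compact subset of $(0,\infty)$. Then there is a unique local solution, with $V-V_\infty$ smooth in time with values in $H^\infty$. It depends continuously on the data, and it is radial if they are. It continues as long as $\|V-V_\infty\|_{H^k}$ stays bounded and $\theta$ stays in a compact subset of $(0,\infty)$.

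For a small $T>0$, introduce
\[
\tau=T-t=e^{-s},\qquad s_0=-\log T,\qquad y=\frac x\tau,\qquad Z=(Q,U)=(q-as,u).
\]
From now on, derivatives and integrals are taken in $y$ unless we say otherwise, and $\|\cdot\|$ is the $L^2(\R^3)$ norm. With $\D=\partial_s+(y+U)\cdot\nabla$, we have
\begin{equation}\label{ss}
\begin{cases}
\D Q+\di U+a=0,\\
\D U+\theta\nabla Q+\nabla\theta=0,\\
\D\Theta+A\di U=b^{-1}\Delta\Theta,\qquad b:=\tau\rho/B.
\end{cases}
\end{equation}
The energy identities for \eqref{ss} are rescalings of those for \eqref{phys}, so the unbounded coefficient $y$ is harmless. We also denote
\[
\Psi=\tau\partial_t\Theta=(\partial_s+y\cdot\nabla)\Theta,\qquad f=(\varphi,v)=Z-\bar Z.
\]
Then $\D\Theta=\Psi+U\cdot\nabla\Theta$, and
\begin{equation}\label{feq}
f_s=Lf+\mathcal N,\qquad\mathcal N=-\big(v\cdot\nabla\varphi,\ \ v\cdot\nabla v+(\theta-1)\nabla Q+\nabla\theta\big).
\end{equation}

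We will often use Moser's inequalities \cite[Chapter 13]{Tay}. For $n=n_1+\dots+n_l\geq1$,
\begin{equation}\label{moser}
\|\nabla^{n_1}g_1\cdots\nabla^{n_l}g_l\|\leq C\sum_i\|\nabla^ng_i\|\prod_{j\neq i}\|g_j\|_{L^\infty},\qquad\|\nabla^nF(g)\|\leq C\|\nabla^ng\|,
\end{equation}
where $F$ is smooth and $g$ takes values in a fixed compact set.

The constants are chosen in the following order: a large $M$, then a large $R$, then $\Pi$, $\delta_1$ and $f_i$ as in Section 2, and finally a small $T$. We write $C_*$ for constants independent of $M$, $R$ and $T$. Constants $C$ may depend on $M$ and $R$, but not on $T$, on the time, or on the parameters introduced below. The notation $g_1\asymp g_2$ means $C^{-1}g_2\leq g_1\leq Cg_2$.

\subsection{Main results}

Let $\chi$ be a smooth radial cutoff with $0\leq\chi\leq1$, equal to $1$ on $B_1$ and to $0$ outside $B_2$. The parameters range over
\[
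\mathcal P=\{(\alpha,\vartheta)\in\R^N\times\R:\ |\alpha|<T^\delta,\ |\vartheta-1|<T^\delta\}.
\]
Define
\[
Z_0=(Q_0,U_0)=\big(\chi(Ty)(\bar Q+as_0)-as_0,\ \chi(Ty)\bar U\big)+\sum_{i=1}^N\alpha_if_i.
\]
The temperature is prepared so that conduction balances the compression work in the core:
\[
\Theta_0=\mathcal K(\vartheta)+\vartheta T^{1-a}h(|y|),\qquad
h(r)=\int_0^r\frac{\chi(T^{1/2}\xi)}{\xi^2}\int_0^\xi\big(e^{Q_0}\di U_0\big)(\zeta)\,\zeta^2\,d\zeta\,d\xi.
\]
The initial data are
\begin{equation}\label{data}
(Q,U,\Theta)(s_0)=(Z_0,\Theta_0)+g,\qquad g\in H^\infty\text{ radial},\quad\|g\|_{H^k}\leq T^2.
\end{equation}
When $g=0$, the gas is initially in a constant state $(1,0,\theta_\infty)$ for $|x|\geq2$.

\begin{theorem}\label{detail}
Assume \eqref{coef}. There is an $R$ such that the following holds for all sufficiently small $T$. For every $g$ as in \eqref{data}, there is $(\alpha,\vartheta)\in\mathcal P$ for which the solution of \eqref{EF} is smooth on $[0,T)\times\R^3$ and satisfies \eqref{rhob}. Moreover,
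\begin{equation}\label{thetab}
|\theta-1|\leq CT^\sigma,\qquad|\partial_t\theta|+|\nabla_x\theta|\leq C(T-t)^{\sigma-1},
\end{equation}
and
\begin{equation}\label{conv}
\big\|\log\big(\tau^a\rho(t,\tau\,\cdot)\big)-\bar Q\big\|_{H^m(B_R)}+\big\|u(t,\tau\,\cdot)-\bar U\big\|_{H^m(B_R)}\leq C\tau^{\delta_1}.
\end{equation}
In particular, $(T-t)^a\rho(t,0)\to1$ as $t\to T$.
\end{theorem}

\section{Pointwise estimates on density and temperature}

We first record the size of the data. Denote
\[
E(t)=\int_{\R^3}\rho\,|\nabla_{t,x}V|^2\,dx,\qquad Y(s)=\|\nabla^{k+1}\Theta(s)\|.
\]

\begin{lemma}\label{initial}
For small $T$ and $(\alpha,\vartheta)\in\mathcal P$, the bounds \eqref{rhob} hold at $t=0$. At this time we also have $E\leq C$ and
\[
\|\nabla^2Z\|+\|\nabla^kZ\|\leq C_*,\qquad
\|\Theta-\mathcal K(\vartheta)\|_{L^\infty}+\|\nabla\Theta\|_{L^\infty}+\|\Psi\|_{L^\infty}+\|\nabla^k\Theta\|\leq CT^{1/6}.
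\]
\end{lemma}

\pf Suppose first that $g=0$. The statements about $\rho$, $u$ and $Z$ follow from \eqref{tail}, since the terms $\alpha_if_i$ contribute at most $CT^\delta$.

For $|y|\leq2T^{-1/2}$ we have $e^{Q_0}\asymp\jy^{-a}$ and $|\nabla^j(e^{Q_0}\di U_0)|\leq C\jy^{-1-a-j}$. Hence $|\nabla^jh|\leq C\jy^{1-a-j}$ in this ball, and $h$ is constant outside it. Because $1-a>\frac13$, this proves the bounds on $\Theta$.

By \eqref{ss},
\[
\Psi=B\big(\vartheta e^{-Q_0}\Delta h-\theta\di U_0\big)-U_0\cdot\nabla\Theta_0.
\]
The function $e^{-Q_0}\Delta h-\di U_0$ vanishes for $|y|\leq T^{-1/2}$ and is $O(\jy^{-1})$ elsewhere. Thus $|\Psi|\leq CT^{1/6}$. The same formulas give $|\nabla_{t,x}V|\leq C(T+|x|)^{-1}$ for $|x|\leq2$, and $\nabla_{t,x}V=0$ for $|x|\geq2$. So $E(0)\leq C\int_{B_2}|x|^{-2-a}dx\leq C$.

Finally, $b^{-1}\leq CT^{-1}$ at the initial time. Adding $g$ therefore changes $\Psi$ by $O(T)$ in $L^2\cap L^\infty$, and the other rescaled quantities by $O(T^2)$. All the bounds persist.
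\epf

The next proposition says that closeness to the profile in the fixed ball $B_R$ controls the solution everywhere.

\begin{proposition}\label{apriori}
There are $M$ and $R$ such that the following holds for small $T$ and $(\alpha,\vartheta)\in\mathcal P$. Suppose that the solution exists on $[s_0,S)$, where $s_0<S\leq\infty$, and satisfies
\begin{equation}\label{core}
\|f(s)\|_X\leq e^{-\delta s}.
\end{equation}
Then \eqref{rhob} holds on this interval, and
\begin{gather}
|\Psi|\leq3\tau^\sigma,\qquad|\nabla\Theta|\leq C\tau^{1/6},\label{ap1}\\
\|\nabla^2\Theta(s)\|^2+\int_s^SY^2\,ds'\leq C\tau^{1/4},\label{ap2}\\
\|\nabla^2Z\|+\|\nabla^kZ\|\leq M/2.\label{ap3}
\end{gather}
If $S<\infty$, the solution extends smoothly beyond $S$.
\end{proposition}

We prove this by bootstrapping. In the rest of this section and in the lemmas of Section 5, we assume \eqref{core} together with
\begin{equation}\label{boot}
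\|\nabla^2Z\|+\|\nabla^kZ\|\leq M,\qquad\|\Psi\|_{L^\infty}+\|\nabla\Theta\|_{L^\infty}\leq4\tau^\sigma
\end{equation}
on $[s_0,S)$. Integrating $\partial_t\Theta=\tau^{-1}\Psi$, we see that $\frac12\leq\theta\leq2$ when $T$ is small.

\begin{lemma}\label{paths}
If $R$ is large in terms of $M$, then \eqref{rhob} holds, and
\begin{gather}
|\nabla Z|+|\nabla^2Z|\leq C_*M\jy^{-1/2},\qquad\|\nabla f\|_{L^\infty(\R^3)}\leq C_*MR^{-1/2}+CT^\delta,\label{decay}\\
C^{-1}\tau\leq b\leq C\tau^{1/3}.\label{bsmall}
\end{gather}
\end{lemma}

\pf By interpolation, $\|\nabla^jZ\|\leq C_*M$ for $2\leq j\leq k$. A radial function $G\in H^1(\R^3)$ satisfies
\[
|G(r)|\leq\int_r^\infty|G'|\leq C_*r^{-1/2}\|\nabla G\|.
\]
We apply this to $|\nabla Z|$ and $|\nabla^2Z|$, and use Sobolev's inequality near the origin. This gives the first bound in \eqref{decay}. The second follows from \eqref{core} inside $B_R$, and from the first bound and \eqref{tail} outside.

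In $B_R$, \eqref{core} gives $\rho\asymp\tau^{-a}$ and $|U|\leq C$. Outside $B_R$ we follow the particle paths $y'=y+U$. Since $U(s,0)=0$, we have $|U|\leq C_*M|y|^{1/2}$. So, while $|y|\geq R$,
\[
\Big|\frac d{ds}\log|y|-1\Big|\leq C_*M|y|^{-1/2}\leq\frac12.
\]
Trace the path through a point with $|y|>R$ backwards, until a time $s_1$ at which $|y(s_1)|=R$ or $s_1=s_0$. On this arc, $\int|y|^{-1/2}ds\leq4$. Along it,
\[
\D q=-\di U,\qquad\D U=-\theta\nabla Q-\nabla\theta,\qquad|\D\log|x||\leq C|y|^{-1/2}.
\]
Thus $q$, $U$ and $\log|x|$ change by at most $C$. At time $s_1$ we have $\rho\asymp1+|x|^{-a}$ and $|U|\leq C$, by \eqref{core} or by Lemma \ref{initial}. This proves \eqref{rhob}. Then \eqref{bsmall} follows from $a<\frac23$.
\epf

The following lemma is where conduction defeats the heating by compression.

\begin{lemma}\label{heat}
For small $T$, \eqref{ap1} holds and $|\nabla^2\Theta|\leq C\tau^{1/3}$.
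\end{lemma}

\pf By Lemma \ref{paths},
\[
|\Delta\Theta|=b\,|\Psi+U\cdot\nabla\Theta+A\di U|\leq C\tau^{1/3}.
\]
For a radial function, $|\Theta_r/r|\leq\frac13\|\Delta\Theta\|_{L^\infty}$. Hence $|\nabla^2\Theta|\leq C\tau^{1/3}$. Interpolation with $|\Theta|\leq C$ gives $|\nabla\Theta|\leq C\tau^{1/6}$.

Next we differentiate the last equation of \eqref{phys} in $t$. In the original variables, $\psi=\Theta_t$ satisfies
\[
D_t\psi-B\rho^{-1}\Delta\psi=\partial_t\log(B/\rho)\,(D_t\Theta+A\di u)-u_t\cdot\nabla\Theta-A'\psi\di u-A\di u_t.
\]
We eliminate $q_t$ and $u_t$ by the first two equations of \eqref{phys}, multiply by $\tau^2$, and use $|u|\leq C$. With $\mathcal H=\D+1-b^{-1}\Delta$, the result is
\begin{equation}\label{source}
|\mathcal H\Psi|\leq C\big(|\Psi|+|\nabla\Theta|+|\nabla Z|\big)^2+C|\nabla^2Z|+C|\nabla^2\Theta|
\leq C\big(\tau^{2\sigma}+\jy^{-1/2}\big).
\end{equation}

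Consider the barrier $\Gamma=\tau^\sigma(2+\jy^{-1})$. Since $-\Delta\jy^{-1}=3\jy^{-5}$, the bound \eqref{bsmall} gives
\[
\mathcal H\Gamma=(1-\sigma)\Gamma-\tau^\sigma\frac{(y+U)\cdot y}{\jy^3}+\frac{3\tau^\sigma}{b\jy^5}
\geq\tau^\sigma-C\jy^{-2}+C^{-1}\tau^{\sigma-1/3}\jy^{-5}.
\]
By Young's inequality, for each $C$ there is a $C'$ with
\[
C\jy^{-1/2}\leq\tfrac12\tau^\sigma+C'\tau^{-9\sigma}\jy^{-5}.
\]
Because $10\sigma<\frac13$, we conclude from \eqref{source} that $\mathcal H\Gamma\geq|\mathcal H\Psi|$ for small $T$.

We have $|\Psi|<\Gamma$ initially, by Lemma \ref{initial}. Also $\Psi\to0$ as $|y|\to\infty$, uniformly on compact time intervals. The maximum principle yields $|\Psi|\leq\Gamma\leq3\tau^\sigma$.
\epf

\section{Energy estimates and proof of Proposition \ref{apriori}}

\begin{lemma}\label{first}
For small $T$, we have $E\leq C\tau^{-1/12}$ and $\|\nabla^2\Theta\|\leq C\tau^{1/8}$.
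\end{lemma}

\pf We work in the original variables. Let $\partial$ be one of $\partial_t,\partial_{x_1},\partial_{x_2},\partial_{x_3}$, and apply it to \eqref{phys}. In the term where $\partial$ falls on $B/\rho$, replace $B\rho^{-1}\Delta\Theta$ by $D_t\Theta+A\di u$. Then each of
\[
D_t\partial q+\di\partial u,\qquad D_t\partial u+\theta\nabla\partial q+\kappa^{-1}\nabla\partial\Theta,\qquad D_t\partial\Theta+A\di\partial u-B\rho^{-1}\Delta\partial\Theta
\]
is bounded by $C|\nabla_{t,x}V|^2$. Multiply them by $\rho\kappa\theta^2\partial q$, $\rho\kappa\theta\,\partial u$ and $\rho B^{-1}\partial\Theta$, respectively. The coupling terms add up to
\[
\rho\kappa\theta^2\di(\partial q\,\partial u)+\rho\theta\di(\partial\Theta\,\partial u),
\]
which is cubic after an integration by parts. The diffusion term has a favorable sign. Thus
\[
\tilde E=\sum_\partial\int\rho\big(\kappa\theta^2|\partial q|^2+\kappa\theta|\partial u|^2+B^{-1}|\partial\Theta|^2\big)dx\asymp E
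\]
satisfies $\frac d{dt}\tilde E\leq C\int\rho|\nabla_{t,x}V|^3dx$.

By Section 4, $\tau|\nabla_{t,x}V|\leq C(\jy^{-1/2}+\tau^\sigma)$. Split the integral at $|x|=R_1\tau$, with $R_1$ large and independent of $T$. For small $T$ we get
\[
\frac{d\tilde E}{dt}\leq\frac{\tilde E}{12\tau}+C\tau^{-a}.
\]
Since $a<1$, the quantity $\tau^{1/12}\tilde E$ is bounded. Finally, $|\Delta_x\Theta|\leq C\rho|\nabla_{t,x}V|$, so
\[
\|\nabla^2\Theta\|^2=\tau\int|\Delta_x\Theta|^2dx\leq C\tau^{1-a}E\leq C\tau^{1/4}.
\]
\epf

By interpolation, for every $\eta>0$,
\begin{equation}\label{interp}
\|\nabla^j\Theta\|\leq\eta Y+C_\eta\tau^{1/8},\qquad2\leq j\leq k.
\end{equation}

\begin{lemma}\label{top}
Let $H=\int b|\nabla^k\Theta|^2$. For small $T$,
\[
H(s)+\int_s^SY^2\,ds'\leq C\tau^{1/4}.
\]
\end{lemma}

\pf The continuity equation gives
\[
\partial_sb+\di\big(b(y+U)\big)=b\,(2-\D\log B)\leq3b.
\]
Apply $\nabla^k$ to the last equation of \eqref{ss} and test with $b\nabla^k\Theta$. We obtain
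\[
\tfrac12H'+(k-\tfrac32)H+Y^2\leq I_1+I_2+I_3,
\]
where
\begin{gather*}
I_1=-\int b\nabla^k\Theta\cdot[\nabla^k,U\cdot\nabla]\Theta,\qquad I_2=-\int b\nabla^k\Theta\cdot\nabla^k(A\di U),\\
I_3=\int\nabla^k\Theta\cdot\big(b\nabla^k(b^{-1}\Delta\Theta)-\nabla^k\Delta\Theta\big).
\end{gather*}
Put $\ell=\nabla\log b=\nabla Q-\nabla\log B$. Then $|\ell|\leq C$, and $\|\nabla^n\ell\|\leq C(1+Y)$ for $1\leq n\leq k-1$.

We estimate $I_1$ directly by \eqref{moser}, and integrate by parts once in $I_2$. Using \eqref{bsmall} and \eqref{interp},
\begin{align*}
|I_1|&\leq C\tau^{1/3}\|\nabla^k\Theta\|\big(\|\nabla^k\Theta\|+\|\nabla^kU\|\big)\leq C\tau^{1/3}(1+Y^2),\\
|I_2|&\leq C\tau^{1/3}\big(Y+\|\nabla^k\Theta\|\big)\|\nabla^{k-1}(A\di U)\|\leq C\tau^{1/3}(1+Y^2).
\end{align*}
The bracket in $I_3$ is a sum of terms
\[
\nabla^{n_1}\ell\cdots\nabla^{n_i}\ell\ \nabla^{n_0}\Delta\Theta,\qquad i\geq1,\quad n:=n_0+\dots+n_i=k-i.
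\]
If $n=0$, such a term has norm at most $C\|\Delta\Theta\|\leq C\tau^{1/8}$. If $n\geq1$, then \eqref{moser} bounds it by
\[
C\|\nabla^n\Delta\Theta\|+C\|\Delta\Theta\|_{L^\infty}\|\nabla^n\ell\|\leq C(Y+\tau^{1/8}).
\]
Taking $\eta$ small in \eqref{interp}, we find $|I_3|\leq\frac14Y^2+C\tau^{1/4}$.

Altogether, $H'+H+Y^2\leq Ce^{-s/4}$ for small $T$. Lemma \ref{initial} gives $H(s_0)\leq CT^{1/4}$, so $H\leq C\tau^{1/4}$. Integration over $[s,S)$ gives the bound on $Y$.
\epf

\begin{lemma}\label{hyp}
If $R$ is large in terms of $M$, and $T$ is small, then $\|\nabla^2Z\|+\|\nabla^kZ\|\leq C_*$.
\end{lemma}

\pf For $j\in\{2,k\}$, let $e_j=\theta|\nabla^jQ|^2+|\nabla^jU|^2$ and $\mathcal E_j=\int e_j$. Apply $\nabla^j$ to the first two equations of \eqref{ss}, and test with $\theta\nabla^jQ$ and $\nabla^jU$. The acoustic terms combine into $\theta$ times a divergence. The terms containing derivatives of $\theta$ are controlled by
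\[
|\D\theta|+|\nabla\theta|\leq C\tau^\sigma,\qquad\|[\nabla^j,\theta]\nabla Q\|+\|\nabla^{j+1}\theta\|\leq C(\tau^{1/8}+Y).
\]
Hence
\begin{equation}\label{Ej}
\tfrac12\mathcal E_j'+\mathcal C_j\leq\tfrac12\int(3+\di U)\,e_j+C(\tau^\sigma+Y),
\end{equation}
where
\[
\mathcal C_j=\int\theta\nabla^jQ\cdot[\nabla^j,(y+U)\cdot\nabla]Q+\nabla^jU\cdot[\nabla^j,(y+U)\cdot\nabla]U.
\]
By Lemma \ref{top} and the Cauchy--Schwarz inequality, for small $T$,
\begin{equation}\label{small}
C\int_{s_0}^se^{s'-s}\big(e^{-\sigma s'}+Y(s')\big)ds'\leq CT^\sigma\leq1.
\end{equation}

\paragraph{Step 1.} Let $j=2$. The field $y$ contributes $2\mathcal E_2$ to $\mathcal C_2$. Therefore
\[
\mathcal E_2'+\mathcal E_2\leq C_*\int|\nabla Z||\nabla^2Z|^2+C(\tau^\sigma+Y).
\]
By \eqref{core}, the integral over $B_R$ is at most $\Lambda(\|\nabla^2\bar Z\|+1)^2$. By \eqref{decay}, the rest is at most $C_*M^3R^{-1/2}$. We take $R\geq M^6$. Then \eqref{small} and Lemma \ref{initial} give $\mathcal E_2\leq C_*$.

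\paragraph{Step 2.} Let $j=k$. By \eqref{decay}, we can make $\|\nabla f\|_{L^\infty}$ as small as we wish by taking $R$ large and then $T$ small. In particular, $|\nabla Z|\leq\Lambda$ and $\nabla(y+U)\geq\frac12c_0I$.

The terms of $\mathcal C_k$ with exactly one derivative on $y+U$ contribute at least $\frac12kc_0\mathcal E_k\geq10\Lambda\mathcal E_k$. Those with all $k$ derivatives on $U$ are bounded by $4\Lambda\mathcal E_k$. The integral on the right of \eqref{Ej} is at most $3\Lambda\mathcal E_k$.

The other terms of the commutator have the form $\nabla^iU\,\nabla^{k+1-i}Z$ with $2\leq i\leq k-1$. Write $Z=\bar Z+f$ in both factors. We use \eqref{tail} when a factor $\bar Z$ is present, and \eqref{moser} applied to $\nabla f$ otherwise. This gives
\[
\|\nabla^iU\,\nabla^{k+1-i}Z\|\leq C_*\Big(1+\sum_{l=2}^{k-1}\|\nabla^lZ\|+\|\nabla f\|_{L^\infty}\|\nabla^kZ\|\Big).
\]
We interpolate the sum between $\mathcal E_2\leq C_*$ and $\mathcal E_k$, and use the smallness of $\nabla f$. These terms then contribute at most $\mathcal E_k+C_*$. Consequently,
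\[
\mathcal E_k'+\mathcal E_k\leq C_*+C(\tau^\sigma+Y),
\]
and \eqref{small} gives $\mathcal E_k\leq C_*$.
\epf

\noindent{\bf Proof of Proposition \ref{apriori}.}\quad Choose $M\geq1$ larger than twice the constants $C_*$ in Lemmas \ref{initial} and \ref{hyp}. Then choose $R$ and $T$ as the lemmas require. By Lemma \ref{initial}, \eqref{boot} holds strictly at $s_0$. As long as it holds, Lemmas \ref{heat} and \ref{hyp} improve it strictly. So it holds on $[s_0,S)$, and the lemmas give all the stated estimates.

Suppose that $S<\infty$. Then $\rho$ and $b$ have positive lower bounds on $[s_0,S)$. Lemma \ref{first} bounds $\partial_tV$, and hence $V-V_\infty$, in $L^2(dx)$. Lemmas \ref{top} and \ref{hyp} bound $\nabla_x^kV$ in $L^2(dx)$. Since $\frac12\leq\theta\leq2$, the solution continues.
\epf

\section{Choice of parameters and blowup}

It remains to find parameters for which \eqref{core} holds for all time. We impose $N+1$ conditions at a finite time $S$, and then let $S\to\infty$. The last condition fixes the sound speed at the center.

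\begin{lemma}\label{terminal}
Let $(\alpha,\vartheta)\in\mathcal P$. Suppose that the solution exists and satisfies \eqref{core} on $[s_0,S]$, and that
\begin{equation}\label{term}
\Pi f(S)=0,\qquad\Theta(S,0)=0.
\end{equation}
Then, with $C$ independent of $S$,
\begin{equation}\label{improved}
\|f(s)\|_X\leq Ce^{-\delta_1s}\quad\text{on }[s_0,S],\qquad|\alpha|\leq CT^{\delta_1},\qquad|\vartheta-1|\leq CT^\sigma.
\end{equation}
\end{lemma}

\pf At $y=0$ we have $\partial_s\Theta=\Psi$. So \eqref{ap1} and \eqref{term} give $|\Theta(s,0)|\leq C\tau^\sigma$. At $s=s_0$ this proves the bound on $\vartheta$. Together with \eqref{ap1} and \eqref{interp}, it also gives
\[
\|\theta-1\|_{H^{m+1}(B_R)}\leq C(\tau^\sigma+Y).
\]
By \eqref{ap3}, $f$ is bounded in $H^{m+2}(B_R)$, so $\|f\|_{H^{m+1}(B_R)}\leq C\|f\|_X^{1/2}$. Since $H^m(B_R)$ is an algebra, the term $\mathcal N$ in \eqref{feq} satisfies
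\[
\|\mathcal N\|_X\leq C\big(\tau^{3\delta/2}+\tau^\sigma+Y\big).
\]
Each of $\frac32\delta$, $\sigma$ and $\frac18$ exceeds $\delta_1$. Hence, by \eqref{ap2},
\[
\int_s^{\min(s+1,S)}\|\mathcal N\|_X\,ds'\leq Ce^{-\delta_1s}.
\]
Duhamel's formula and \eqref{term} give
\begin{align*}
\Pi f(s)&=-\int_s^Se^{(s-s')L}\Pi\mathcal N(s')\,ds',\\
(I-\Pi)f(s)&=e^{(s-s_0)L}(I-\Pi)f(s_0)+\int_{s_0}^se^{(s-s')L}(I-\Pi)\mathcal N(s')\,ds'.
\end{align*}
Summing over unit intervals and using \eqref{dich}, we bound both integrals by $Ce^{-\delta_1s}$.

In $X$ we have $f(s_0)=\sum\alpha_if_i+O(T^2)$. The first identity at $s=s_0$ thus gives $|\alpha|\leq CT^{\delta_1}$, and so $\|f(s_0)\|_X\leq CT^{\delta_1}$. The second identity now completes the proof.
\epf

\noindent{\bf Proof of Theorem \ref{detail}.}\quad Fix $g$. Let $\mathcal O$ be the set of $(\alpha,\vartheta,S)\in\mathcal P\times[s_0,\infty)$ for which the solution exists on $[s_0,S]$ and satisfies \eqref{core} strictly there. By continuous dependence, $\mathcal O$ is relatively open, and
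\[
\Phi(\alpha,\vartheta,S)=\big(\Pi f(S),\,\Theta(S,0)\big)\in\R^N\times\R
\]
is continuous on it.

We claim that the zeros of $\Phi$ with $S$ in a given compact interval form a compact subset of $\mathcal O$. Let $(\alpha_n,\vartheta_n,S_n)$ be zeros converging to $(\alpha,\vartheta,S)$. Since $\delta<\delta_1<\sigma$ and $T$ is small, \eqref{improved} shows that $(\alpha,\vartheta)\in\mathcal P$. By continuous dependence, the limiting solution satisfies
\[
\|f(s)\|_X\leq Ce^{-\delta_1s}\leq\tfrac12e^{-\delta s}
\]
on the part of $[s_0,S]$ where it exists. By Proposition \ref{apriori}, it exists beyond $S$. So the limit belongs to $\mathcal O$, and the claim follows.

By the general homotopy invariance of the Brouwer degree \cite{Dei}, the degree of $\Phi(\cdot,\cdot,S)$ at $0$, on the slice of $\mathcal O$ at $S$, does not depend on $S$. For $S=s_0$, the map is
\[
(\alpha,\vartheta)\mapsto\Big(\sum\alpha_i\Pi f_i,\ \mathcal K(\vartheta)\Big)
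\]
plus a constant vector of size $O(T^2)$. It has exactly one zero, which is nondegenerate and lies in the slice. The degree is therefore $\pm1$, and $\Phi(\cdot,\cdot,S)$ has a zero for every $S$.

Take zeros with $S_n\to\infty$, and a limit point $(\alpha,\vartheta)\in\mathcal P$ of their parameters. The argument for the claim shows that the corresponding solution exists for all $s\geq s_0$ and satisfies \eqref{improved}. This gives \eqref{conv}. Proposition \ref{apriori} gives \eqref{rhob} and the derivative bounds in \eqref{thetab}. Integrating in time, and using Lemma \ref{initial} and the bound on $\vartheta$, we obtain $|\theta-1|\leq CT^\sigma$.
\epf

\noindent{\bf Proof of Theorem \ref{main}.}\quad Take $g=0$ and $T$ so small that $CT^\sigma\leq\varepsilon$. By \eqref{thetab},
\[
|\theta(t,x)-\theta(t',x)|\leq C|t-t'|^\sigma.
\]
Let $d=|x-x'|\leq T$. If $T-t\geq d$, the gradient bound gives $|\theta(t,x)-\theta(t,x')|\leq Cd^\sigma$. If $T-t<d$, we get the same bound by comparing both values with those at time $T-d$. Hence $\theta\in C^\sigma([0,T]\times\R^3)$.
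\epf

\begin{appendices}
\section{Construction of the isothermal profile}

Here we prove Proposition \ref{profile}. Apart from the objects in its statement, the notation is independent of the previous sections.

Let $r=|y|$ and $a=2-2\beta$. The equations \eqref{prof} are equivalent to
\begin{equation}\label{A1}
(W'-1)(W^2-1)=2\Big(\frac Wr-\beta\Big),\qquad\bar Q'=-W(W'-1).
\end{equation}
This is the similarity equation studied in \cite{JT}. We take $z=W^2-1\geq-1$ as the independent variable, and $P=W'$ as the unknown. The center is $z=-1$ and the sonic point is $z=0$. By \eqref{A1}, the ratio $W/r$ equals
\[
G=G(z,P):=\beta-\tfrac12(1-P)z.
\]
We will solve
\begin{equation}\label{A2}
z(1+z)P\frac{dP}{dz}=F(z,P):=(1+z)P(1-P)+G(P-G),
\end{equation}
and recover $W$ in Step 5. Along a solution of \eqref{A2},
\begin{equation}\label{A3}
2(1+z)P\frac{dG}{dz}=G(P-G).
\end{equation}
In Steps 1--4, a prime denotes $d/dz$.

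For $\lambda\in[\sqrt3,2]$, set
\[
p=\frac1{\lambda^2-\lambda+1},\quad\beta=\lambda p,\quad\mu=\lambda^2-1\in[2,3],\quad d_1=1-p,\quad d_2=\beta+\frac p2.
\]
For $\sqrt3<\lambda<2$ we then have $0.47<a<\frac23$. Writing $P=p+X$,
\begin{equation}\label{A4}
F=X(\mu p-X)+z(d_1-X)\Big(d_2+\frac X2\Big)-\frac{z^2}4(d_1-X)^2.
\end{equation}

We use the Briot--Bouquet theorem \cite{Hil}. If $H$ is analytic near $(0,0)$, $H(0,0)=0$, and $\partial_XH(0,0)$ is not a positive integer, then $x\,dX/dx=H(x,X)$ has a unique analytic solution with $X(0)=0$. This solution depends continuously on analytic parameters.

\paragraph{Step 1. Two approximate solutions.} Define the residual $\mathcal R[P]=F(z,P)-z(1+z)PP'$. For $\mu>2$, let
\[
p_1=\frac{d_1d_2}{(\mu-1)p},\qquad n_2=2p_1^2-\Big(d_2+p-\frac{d_1}2\Big)p_1+\frac{d_1^2}4,\qquad p_2=\frac{n_2}{(\mu-2)p},
\]
and put $P_1=p-p_1z$ and $P_2=p-p_1z+p_2z^2$. Substituting in \eqref{A4} gives
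\[
\mathcal R[P_1]=-n_2z^2+O(z^3).
\]
With $\zeta=p_2z/p_1$, it also gives the exact identity
\begin{equation}\label{A5}
\begin{split}
z^{-3}\mathcal R[P_2]={}&p_2\Big[(5-3\zeta)p_1+\frac{d_1}2-d_2-2p\Big]\\
&-(1-\zeta)\Big[\frac{1-\zeta}2p_1^2+\frac{d_1p_1}2+\frac{(1-\zeta)z}4p_1^2+(1-2\zeta)p_1^2\Big].
\end{split}
\end{equation}

We have $\frac13\leq p\leq\frac12$, $\beta\geq\frac23$ and $p_1=d_2(\lambda^2-\lambda)/(\lambda^2-2)$. Hence
\[
p_1\geq d_2\geq\max\Big(2p,\frac56\Big),\qquad p\leq d_1\leq\frac45p_1.
\]
It follows that
\[
n_2\geq\frac34p_1^2,\qquad p_2\geq\frac{3p_1^2}{4p}\geq\frac32p_1^2.
\]
The parabola $P_2$ therefore has its minimum at $z_*=p_1/(2p_2)\leq\frac25$. Its minimum value $P_*$ lies in $[\frac23p,p)$.

For $0\leq z\leq z_*$ we have $0\leq\zeta\leq\frac12$. The first bracket in \eqref{A5} is then at least $\frac74p_1$, so the first term is at least $\frac{21}8p_1^3\geq\frac{35}{16}p_1^2$. The second bracket is at most $(\frac12+\frac25+\frac1{10}+1)p_1^2=2p_1^2$. Thus
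\begin{equation}\label{A6}
\mathcal R[P_2]\geq\tfrac3{16}p_1^2z^3\qquad\text{for }0\leq z\leq z_*.
\end{equation}
In particular, $\mathcal R[P_2]=n_3z^3+O(z^4)$ with $n_3\geq\frac3{16}p_1^2$.

\paragraph{Step 2. From the center to the sonic point.} Let $P_c=(1+2\beta)/3\in(p,1)$. Write \eqref{A2} as $(1+z)P'=F/(zP)$. At $(z,P)=(-1,P_c)$ the right side vanishes, and its derivative in $P$ is $-\frac32$. So there is an analytic solution with $P(-1)=P_c$, depending continuously on $\lambda$. Its initial slope is $-\frac35(1-P_c)<0$.

For $-1<z<0$,
\[
F(z,P_c)=(1+z)(1-P_c)\Big(P_c+\frac G2\Big)>0,\qquad F(z,p)=d_1d_2z-\frac{d_1^2z^2}4<0.
\]
Since $z(1+z)<0$, the solution stays in $(p,P_c)$ and exists on all of $(-1,0)$.

On $[-\frac12,0)$, \eqref{A4} gives
\[
zX'=\omega_0X+O(|z|),\qquad\omega_0=\frac{\lambda^2p-P}{(1+z)P}\geq(\lambda-1)p\geq\frac15.
\]
Integrating in the variable $-\log|z|$, we get $X=O(|z|^{1/5})$. Then $\omega_0=\mu+O(|z|^{1/5})$ with $\mu\geq2$, and a second integration gives $X=O(|z|)$. These bounds are uniform in $\lambda$.

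\paragraph{Step 3. Smooth crossing.} Let $\tilde P$ be analytic with $\tilde P(0)=p$. The difference $Y=P-\tilde P$ satisfies
\begin{equation}\label{A7}
zY'=\omega Y+\frac{\mathcal R[\tilde P]}{(1+z)P},
\end{equation}
where
\[
\omega=\frac1{(1+z)P}\Big(\frac{F(z,P)-F(z,\tilde P)}{P-\tilde P}-z(1+z)\tilde P'\Big)=\mu+O(|z|).
\]
The quotient here is a polynomial in $z$, $P$ and $\tilde P$. For $z<0$, set
\[
J=|z|^\mu\exp\int_0^z\frac{\omega(\xi)-\mu}\xi\,d\xi=|z|^\mu\big(1+O(|z|)\big).
\]
Then $(Y/J)'=\mathcal R[\tilde P]/(z(1+z)PJ)$.

Let $2<\mu<3$ and take $\tilde P=P_2$. Then
\[
(Y/J)'=\frac{n_3}p|z|^{2-\mu}+O(|z|^{3-\mu}),
\]
which is integrable up to $z=0$. Therefore
\begin{equation}\label{A8}
P=p-p_1z+p_2z^2+K(\lambda)|z|^\mu+O(|z|^3)\qquad\text{as }z\to0^-,
\end{equation}
where $K=(Y/J)(-\frac12)+\int_{-1/2}^0(Y/J)'dz$. By dominated convergence, $K$ is continuous on $(\sqrt3,2)$. The error in the formula for $(Y/J)'$ is uniform for $\lambda$ near $2$, so
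\[
K=\frac{2^{\mu-3}n_3}{(3-\mu)p}+O(1)\to+\infty\qquad\text{as }\lambda\to2.
\]

For the other endpoint take $\tilde P=P_1$, whose coefficients are bounded uniformly in $\lambda$. Now
\[
(Y/J)'=\frac{n_2}p|z|^{1-\mu}+O(|z|^{2-\mu}).
\]
Integrating from $-\frac12$, we obtain $Y/J=p_2|z|^{2-\mu}-2^{\mu-2}p_2+O(1)$, uniformly for $2<\mu\leq\frac52$. Multiply by $J$ and compare with \eqref{A8} as $z\to0^-$. This shows that
\[
K=-2^{\mu-2}p_2+O(1)\to-\infty\qquad\text{as }\lambda\to\sqrt3.
\]
We fix $\lambda\in(\sqrt3,2)$ with $K(\lambda)=0$.

Since $\mu$ is not an integer, \eqref{A2} has an analytic solution $\tilde P$ near $z=0$ with $\tilde P(0)=p$. Its Taylor expansion begins with $P_2$. For this choice, $Y/J$ is constant, while $Y=O(|z|^3)$ by \eqref{A8}. Hence $Y=0$, and $P$ continues analytically through $z=0$. Comparing cubic terms in \eqref{A7}, with $\tilde P=P_2$, gives
\begin{equation}\label{A9}
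P-P_2=\frac{n_3}{(3-\mu)p}z^3+O(z^4).
\end{equation}

\paragraph{Step 4. Beyond the sonic point.} Let $z>0$. As long as $P>0$, the equation \eqref{A3} and $G(0,p)=\beta$ give $0<G\leq\beta\sqrt{1+z}$. So $P=1+2(G-\beta)/z\leq2$. To continue the solution for all $z>0$, it suffices to show that $P>P_*$.

By \eqref{A9}, $P>P_2$ for small $z>0$. At a first contact in $(0,z_*]$, \eqref{A6} and \eqref{A7} would give $(P-P_2)'>0$, which is impossible. Thus $P>P_2\geq P_*$ on $(0,z_*]$.

Suppose that $P$ first reaches $P_*$ at some $z_1>z_*$. Then $G(z_1,P_*)>0$. Since $G(z,P_*)$ decreases in $z$, it is positive on $[z_*,z_1]$. On this interval,
\[
\partial_zF(z,P_*)=(1-P_*)\Big(G(z,P_*)+\frac{P_*}2\Big)>0.
\]
Also $F(z_*,P_*)=\mathcal R[P_2](z_*)>0$, because $P_2'(z_*)=0$. Hence $F(z_1,P_*)>0$ and $P'(z_1)>0$, a contradiction.

We have obtained an analytic solution on $[-1,\infty)$ with $P_*\leq P\leq2$ and $G>0$.

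\paragraph{Step 5. Return to the radial variable.} For $W\in\R$, define $r(W)=W/G$, with $G$ evaluated along the solution at $z=W^2-1$. This function is smooth and odd, and \eqref{A3} gives $dr/dW=1/P$. Its inverse $W(r)$ is therefore smooth and odd on $\R$, with $dW/dr=P$ and $W/r=G$. By the definition of $G$, it solves the first equation in \eqref{A1}. The second equation defines a smooth even function $\bar Q$ with $\bar Q(0)=0$. So $\bar Z$ is smooth on $\R^3$.

The eigenvalues of $\nabla w$ are $dW/dr$ and $W/r$. Both lie in $[P_*,2]$, and we take $c_0=P_*$. For large $r$, \eqref{A1} gives $dW/dr-1=O(r^{-2})$. Hence
\[
W=r+O(1),\qquad\frac{d\bar Q}{dr}=-\frac ar+O(r^{-2}).
\]
Differentiating \eqref{A1} repeatedly, we find $\partial_r^j(W-r)=O(r^{-1-j})$ and $\partial_r^j\bar Q=O(r^{-j})$ for $j\geq1$. This proves \eqref{tail}.
\epf
\end{appendices}

\begin{thebibliography}{99}

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids. {\it Forum Math. Pi} 13 (2025), e6.

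\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$. arXiv:2310.05325.

\bibitem{CHL} G. Chen, T. Huang and W. Liu, Poiseuille flow of nematic liquid crystals via the full Ericksen--Leslie model. {\it Arch. Ration. Mech. Anal.} 236 (2020), 839--891.

\bibitem{CHX} G. Chen, T. Huang and X. Xu, Singularity formation for full Ericksen--Leslie system of nematic liquid crystal flows in dimension two. arXiv preprint, 2023.

\bibitem{CCSV} J. Chen, G. Cialdea, S. Shkoller and V. Vicol, Vorticity blowup in 2D compressible Euler equations. arXiv:2407.06455.

\bibitem{CSV} J. Chen, S. Shkoller and V. Vicol, Smooth and stable Euler implosions. arXiv:2605.00808.

\bibitem{CFK} E. Chiodaroli, E. Feireisl and O. Kreml, On the weak solutions to the equations of a compressible heat conducting gas. arXiv:1307.0640.

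\bibitem{CRS} S. Cicortas, I. Rodnianski and E. Sandine, Instability of self-similar implosions for the compressible Euler equations. arXiv:2611.07762.

\bibitem{DH} C. M. Dafermos and L. Hsiao, Development of singularities in solutions of the equations of nonlinear thermoelasticity. {\it Quart. Appl. Math.} 44 (1986), 463--474.

\bibitem{Dei} K. Deimling, {\it Nonlinear Functional Analysis}. Springer, 1985.

\bibitem{GH} Y. Gu and X. Huang, Implosion for the three-dimensional full compressible Navier--Stokes equations. arXiv:2612.07259.

\bibitem{Gud} G. Guderley, Starke kugelige und zylindrische Verdichtungsst\"osse in der N\"ahe des Kugelmittelpunktes bzw. der Zylinderachse. {\it Luftfahrtforschung} 19 (1942), 302--312.

\bibitem{Hen} H. Hennion, Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens. {\it Proc. Amer. Math. Soc.} 118 (1993), 627--634.

\bibitem{Hil} E. Hille, {\it Ordinary Differential Equations in the Complex Domain}. Wiley, 1976.

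\bibitem{JT} H. K. Jenssen and C. Tsikkou, Multi-d isothermal Euler flow: existence of unbounded radial similarity solutions. arXiv:1904.06537.

\bibitem{Kaw} S. Kawashima, {\it Systems of a hyperbolic-parabolic composite type, with applications to the equations of magnetohydrodynamics}. Thesis, Kyoto University, 1983.

\bibitem{LZ} J. Li and Y. Zhai, Implosion for the compressible Euler equations with uniformly bounded entropy. arXiv:2612.20924.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I, II. {\it Ann. of Math.} 196 (2022), 567--778 and 779--889.

\bibitem{Serre} D. Serre, Five open problems in compressible mathematical fluid dynamics. {\it Methods Appl. Anal.} 20 (2013), 197--210.

\bibitem{SWWZ} F. Shao, D. Wei, S. Wang and Z. Zhang, Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases. arXiv preprint, 2025.

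\bibitem{Tay} M. E. Taylor, {\it Partial Differential Equations III: Nonlinear Equations}. Springer, 1996.

\bibitem{VH} A. I. Vol'pert and S. I. Hudjaev, On the Cauchy problem for composite systems of nonlinear differential equations. {\it Math. USSR-Sb.} 16 (1972), 517--544.

\bibitem{Zab} E. I. Zababakhin, Cumulation of energy and its limits. {\it Usp. Fiz. Nauk} 85 (1965), 721--726.

\bibitem{ZS} E. I. Zababakhin and V. A. Simonenko, A converging shock wave in a heat-conducting gas. {\it Prikl. Mat. Mekh.} 29 (1965).

\bibitem{ZR} Ya. B. Zel'dovich and Yu. P. Raizer, {\it Physics of Shock Waves and High-Temperature Hydrodynamic Phenomena}. Academic Press, 1966--1967.

\end{thebibliography}

\end{document}
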